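# Positive metric entropy in the restricted three-body problem

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that in the restricted planar circular three-body problem the bounded orbits with a positive Lyapunov exponent form a set of positive Lebesgue measure, for every mass ratio close to, but different from, $1/2$. These orbits fill most of a region between two invariant tori near parabolic infinity.

## 1. Introduction and the statement of main results

The homoclinic tangle that Poincaré found in the three-body problem has since been described by horseshoes, in the work of Alekseev, Moser [Mo], Llibre and Simó [LS] and many others. Horseshoes have zero volume, while in numerical experiments irregular orbits seem to fill whole regions. This leaves the following question.

*Do the chaotic orbits of a three-body problem form a set of positive Lebesgue measure?*

Here an orbit is chaotic if it has a positive Lyapunov exponent. On a compact invariant region, by Pesin's formula [Pe], the question is whether the metric entropy is positive.

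Gorodetski and Kaloshin [GK] proved that, for Baire generic parameters in suitable open sets, there are hyperbolic sets near parabolic infinity whose Hausdorff dimension is arbitrarily close to maximal. They deduced that oscillatory motions have full dimension. In this paper we pass from dimension to measure, and answer the question affirmatively for an interval of masses.

### 1.1. The restricted planar circular three-body problem

In rotating polar coordinates the problem (RPC3BP) has the Hamiltonian
$$H=\frac{P_r^2}{2}+\frac{\Gamma^2}{2r^2}-\frac1r-\Gamma+\Delta H,\qquad \Delta H=\frac1r-\frac{\mu}{d_1}-\frac{1-\mu}{d_2}.$$
Here $\Gamma$ is the angular momentum, and $d_1,d_2$ are the distances to the primaries of masses $\mu$ and $1-\mu$. Let $\Pi_G=\{H=-G\}$ be the surface of Jacobi constant $2G$.

**Theorem 1.** *For every $\eta\in(0,1)$ there is $\mu_0<1/2$ with the following property. For each $\mu\in(\mu_0,1/2)$ and all $G$ in a nonempty open set, $\Pi_G$ contains a compact collision-free invariant region bounded by two invariant tori. The orbits with a positive Lyapunov exponent occupy at least the proportion $1-\eta$ of the area of an annular cross-section of this region.*

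*In particular, the flow on this region has positive entropy with respect to Liouville measure, and the bounded orbits with a positive Lyapunov exponent have positive Lebesgue measure in the four-dimensional phase space.*

These orbits are very long cometary ellipses. They are bounded, so the theorem does not decide the conjecture of Kolmogorov and Alekseev that oscillatory motions have measure zero. The method needs $\mu$ close to $1/2$, and we make no claim for other masses.

**Relation to recent work.** Guardia, Martín and Seara [GMS] computed the splitting of the manifolds of infinity for all masses. Newhouse domains in the RPC3BP were constructed in [GK] and [GMP]. Positive metric entropy is known for some singular potentials on the torus [Kn, DL], and after a suitable smooth perturbation near an elliptic periodic point [BT]. To our knowledge it was not known for any three-body problem.

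Recently OpenAI [OA] proved that the standard map of the torus has positive entropy at all large parameters, and Slijepčević [Sl] made this quantitative. We take two ideas from [OA]: that cancellations between rapidly growing matrix products are rare, and that rapid growth makes past and future nearly independent. Section 5 follows the cancellation argument of [OA], with a polynomial gain.

Their theorems cannot be applied here. They concern one exact map, which spreads a curve over the whole torus in one step. In our problem orbits diffuse slowly across an annulus, and near its boundary the dynamics is not understood. Sections 6 and 7 contain a different argument for this situation.

### 1.2. Reduction to area-preserving maps

For large $\Lambda$ put $\kappa=\Lambda^{-1.1}$. Define a map $F_\Lambda(x,y)=(x',y')$ of $\mathbb T\times\mathbb R$, where $\mathbb T=\mathbb R/2\pi\mathbb Z$, by
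$$y_1=y+\sin x,\quad x_1=x+\pi+\kappa y_1,\quad y'=y_1+\sin x_1,\quad x'=x_1+\Lambda y'.\tag{1.1}$$
The two kicks nearly cancel on the circles $\kappa y=0$ and $\kappa y=2\pi$, and this produces invariant curves. Between these circles $F_\Lambda$ is close to a standard map with a large, slowly varying parameter. We consider maps defined on the annulus $-1\le\kappa y\le2\pi+1$.

**Theorem 2.** *Given $\eta>0$, let $\Lambda$ be large. Every exact area-preserving map $F$ sufficiently $C^{10}$-close to $F_\Lambda$ has an invariant annulus $\mathcal A$ bounded by two invariant curves. Its upper Lyapunov exponent is at least $\frac12\log\Lambda$ on a proportion $1-\eta$ of $\mathcal A$.*

**Theorem 3.** *Fix $\Lambda>1$ and a $C^{10}$-neighborhood of $F_\Lambda$. For each $\mu<1/2$ close enough to $1/2$, and all $G$ in a nonempty open set, the flow on $\Pi_G$ has an exact area-preserving Poincaré map which, in suitable coordinates, lies in this neighborhood.*

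### 1.3. Scheme of the proof

Step 1. For $\mu$ near $1/2$ two harmonics of the splitting at infinity are comparable. The return map of long ellipses, known as the Kepler map [Pt], then converges to a standard map with two saddles (Section 2).

Step 2. We give these saddles slightly different energies. The separatrix map [Ch] of this pair converges to $F_\Lambda$. This proves Theorem 3 (Section 3).

Step 3. We construct the annulus and finite-time stable and unstable foliations (Section 4), and show that long cancellations are rare (Section 5).

Step 4. The probability of losing growth in one time direction is bounded by the probability of losing it in both. This gives growth along orbit segments of any length that avoid the boundary layers (Section 6).

Step 5. The conditional probability of a loss caused by the boundary layers is a submartingale. An energy estimate shows that it is nearly constant across the annulus (Section 7). An induction on time then completes the proof (Section 8).

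The letters $C,c$ denote positive constants that may change from line to line.

## 2. Dynamics near parabolic infinity

For $\lambda>0$ define $f_{\lambda,b}$ on $(\mathbb R/4\pi\mathbb Z)\times\mathbb R$ by
$$P'=P+\frac{4\sinh^2(\lambda/2)}{\lambda}\Big(\sin X+b\sin\frac X2\Big),\qquad X'=X+\lambda P'.$$

**Proposition 2.1.** *Fix $\lambda,b>0$. Let $G=G(\mu)$ be the large solution of $1-2\mu=16\sqrt2\,b\,G^2e^{-G^3/3}$. As $\mu\uparrow1/2$, a Poincaré map on $\Pi_G$ converges, after an affine change of canonical coordinates, to $f_{\lambda,b}$ with all derivatives on compact sets.*

### 2.1. Equations and the splitting formula

Put $\omega=G^3$ and $J=G^2(\Gamma-G)$. For the osculating Kepler orbit, let $E$ be the energy, $\omega v$ the time since pericenter, and $\xi$ the angle of the pericenter in the rotating frame. On $\Pi_G$ we have $G^2E=J+W/\omega$, where $W(v,\xi,J)=-G^5\Delta H$. With $v$ as time and $\theta=\xi+\omega v$, the equations are
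$$\theta'=-W_J,\qquad J'=W_\xi,\qquad (J+W/\omega)'=W_v/\omega.\tag{2.1}$$

The Kepler parabola is singular only at $v=\pm i/3$, and $r\asymp G^2\langle v\rangle^{2/3}$, where $\langle v\rangle=1+|v|$. Also $\Delta H=O(r^{-3})$. Hence, for fixed $a<1/3$ and $\sigma>0$, the function $W$ is holomorphic and
$$|W|\le CG^{-1}\langle v\rangle^{-2}\tag{2.2}$$
on the domain
$$|\operatorname{Im}v|\le a+c|\operatorname{Re}v|,\quad|\operatorname{Im}\xi|\le\sigma+1,\quad|J|\le c\langle v\rangle^{-2/3},\quad|\mu-\tfrac12|\le\tfrac14.$$
By the scaling of the Kepler problem, (2.2) also holds along a long ellipse up to its apocenter, for $J$ within $c\langle v\rangle^{-2/3}$ of its scaled energy. Derivatives of $W$ are bounded by Cauchy's inequality.

Put $\varepsilon=8\sqrt\pi\,\mu(1-\mu)G^{7/2}e^{-2G^3/3}$. We use [GMS, Theorem 2.1], which is uniform in $\mu\in(0,1/2]$. Let $r_h,y_h,\alpha_h$ be the scaled radius, radial velocity and angle along the parabola, and fix a suitable $v^*>0$. At radius $G^2r_h(v^*)$ and polar angle $\varphi$, the value of $GP_r$ on the unstable manifold of infinity minus its value on the stable one is, for our choice of $G$,
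$$-\frac{\varepsilon}{y_h(v^*)}\big(\sin2\theta\pm b\sin\theta+O(G^{-1/2})\big),\qquad\theta=\varphi-\alpha_h(v^*)+\omega v^*.\tag{2.3}$$
The overall sign reflects the positivity of the second harmonic of the Melnikov potential; see also [GK, Proposition 6.1]. Replacing $\theta$ by $\theta+\pi$ if necessary, we take the sign of $b$ to be plus.

We need this formula for complex phases, and for energies much larger than $\varepsilon$.

### 2.2. Proof of Proposition 2.1

*Two graphs.* Put $S=\varepsilon^{-0.55}$. Let $\operatorname{Re}v$ be bounded, $|\operatorname{Im}v|\le a$, $|\operatorname{Im}\xi|\le\sigma$ and $|J_0|\le cS^{-2/3}$. There is a unique solution of (2.1) on the horizontal segment from $v$ to $v\pm S$ with angle $\xi$ at $v$ and with $J=J_0$ at the far end. Indeed, by (2.2) the integral equations define a contraction, with constant $O(G^{-1})$, in the norm $\sup|J|+\sup\langle\cdot\rangle^{-1/3}|\theta|$.

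Let $j^\pm(v,\xi;J_0)$ be the value of $J$ at $v$. It is holomorphic in all variables, including $\mu$ when $G$ and $S$ are held fixed. Along the solution $\theta$ varies by $O(G^{-1})$. Moreover $\partial_{J_0}j^\pm=1+o(1)$, and $j^\pm-J_0=O(G^{-4})$ by the last equation in (2.1).

Put $d=j^--j^+$. The Poincaré integral invariant gives $\oint j^\pm d\xi=2\pi J_0$, so $d$ has zero mean in $\xi$.

Moving the far end by $O(1/\omega)$ changes $J$ there by $O(S^{-2})$. Thus both graphs are invariant up to this error. Follow a solution on the graph $j^-$ from $(v,\xi)$ to $(v',\xi')$, where $|v'-v|\le\sigma/\omega$. Gronwall's inequality gives
$$\xi'+\omega v'=\xi+\omega v+O\big(\tfrac1{G\omega}\big),\qquad d(v',\xi')=\big(1+O(\tfrac1{G\omega})\big)d(v,\xi)+O(S^{-2}).\tag{2.4}$$

*A rough bound.* Let $N(t)=\sup_{|\operatorname{Im}\xi|\le1}|d(it,\xi)|$. By (2.4), on the lines $\operatorname{Im}\xi=\pm(\sigma-1)$ we have
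$$|d(it,\xi)|\le2N(t\pm(\sigma-1)/\omega)+O(S^{-2}).$$
Since $d$ has zero mean, its Fourier expansion gives
$$N(t)\le Ce^{-k\sigma}\max_\pm N(t\pm(\sigma-1)/\omega)+O(S^{-2}),$$
with an absolute constant $C$. Here $k=1$ in general, and $k=2$ for $\mu=1/2$, when $W$ is $\pi$-periodic.

Take $a$ close to $1/3$ and $\sigma$ large, and iterate. We obtain $N(0)\le e^{-0.333k\omega}+O(S^{-2})$. For our mass $|1-2\mu|\le\varepsilon^{0.499}$, so the Schwarz lemma in $\mu$ gives $N(0)\le\varepsilon^{0.99}$. The Schwarz lemma in $J_0$ then gives
$$d(0,\xi;J_0)=d(0,\xi;0)+o(\varepsilon)\qquad(|J_0|\le\varepsilon^{0.39},\ |\operatorname{Im}\xi|\le1).\tag{2.5}$$

*The asymptotics for $J_0=0$.* By the last equation in (2.1), the manifolds of infinity have $J=O(S^{-2})$ at $|v|\approx S$. They therefore lie within $O(S^{-2})$ of the graphs $j^\pm$. These graphs have slopes $o(1)$, and a change of $GP_r$ at a fixed position changes $J$ by $y_h+o(1)$ times as much. Hence (2.3), transported to $v=0$ by (2.4), gives for real $\xi$
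$$d(0,\xi;0)=-\varepsilon(\sin2\xi+b\sin\xi)+o(\varepsilon).\tag{2.6}$$

To extend this to complex $\xi$, put $V(u)=4|u|-u^2/\omega$ and maximize
$$\Phi(s,\xi)=\log|d(is/\omega,\xi;0)|-V(s+\operatorname{Im}\xi)-(\operatorname{Im}\xi)^2/(2\omega)$$
over $|s|\le\omega/4$ and $|\operatorname{Im}\xi|\le1$. The maximum is at least $\log\varepsilon-C$. So at a maximum point $|d|\ge c\varepsilon$, and the additive error in (2.4) is negligible there. We exclude three locations.

- If $|s|\ge\omega/4-1$, then $\Phi\le-0.9\,\omega<\log\varepsilon-C$.
- If $|\operatorname{Im}\xi|=1$, transport to $\operatorname{Im}\xi\approx0$ increases $\Phi$ by $1/(2\omega)-O(1/(G\omega))>0$.
- Where $s+\operatorname{Im}\xi\ne0$, the function $\Phi$ is strictly subharmonic in $\xi$.

Thus $s+\operatorname{Im}\xi=0$ at the maximum. Transport to $v=0$ then leads to a point with $\operatorname{Im}\xi=O(1/(G\omega))$. There $|d|\le C\varepsilon$, by (2.6) and the three lines theorem. Hence $|d(0,\xi;0)|\le C\varepsilon$ for $|\operatorname{Im}\xi|\le1$. By Vitali's theorem, (2.6) holds on every smaller strip.

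*The return map.* Let $T(J)=2\pi(-2J)^{-3/2}$ be the scaled period, and put $k_0=2\sinh^2(\lambda/2)$. Choose $J_*<0$ such that
$$\omega T(J_*)\in2\pi\mathbb Z,\qquad\omega\varepsilon T'(J_*)\to k_0.$$
Then $|J_*|\asymp(\omega\varepsilon)^{2/5}$, so (2.5) applies and $S\ll T(J_*)$. On the section $v=-S$ write $J_0=J_*-\varepsilon y$, with $(\theta,y)$ in a small complex neighborhood of a real compact set.

The orbit reaches $v=0$ on the graph $j^-(\cdot\,;J_0)$. This point lies on the graph $j^+(\cdot\,;J_1)$ with $J_1=J_0+(1+o(1))d$. So the orbit reaches $v=S$ with coordinates $(\theta+o(1),J_1)$.

On the rest of the revolution, (2.1) shows that $J$ changes by $O(S^{-2})=o(\varepsilon)$ and that $\theta$ drifts by $o(1)$. At the apocenter $v$ is replaced by $v-T(G^2E)$, which adds $-\omega T(J_1)+o(1)$ to $\theta$. The return map therefore converges on the complex neighborhood to
$$y'=y+\sin2\theta+b\sin\theta,\qquad\theta'=\theta+k_0y'.$$
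This is $f_{\lambda,b}$ in the coordinates $X=2\theta$, $P=2k_0y/\lambda$. Cauchy's inequality gives convergence of the derivatives. ∎

## 3. The separatrix map of two saddles

For small $\lambda$, the map $f=f_{\lambda,b}$ is $O(\lambda^2)$-close to the time-$\lambda$ map of the Hamiltonian $P^2/2+\cos X+2b\cos(X/2)$. It has saddles $O_0$ at $X=0$ and $O_1$ at $X=2\pi$. We use two known results.

1. *Uniform Birkhoff normal form* (Fontich and Simó [FS]). Near each saddle there are holomorphic symplectic coordinates $(u,v)$, on a polydisc independent of $\lambda$, in which $f(u,v)=(e^{\lambda\nu}u,e^{-\lambda\nu}v)$ with $\nu=\nu(uv)$. They converge to normal coordinates of the flow as $\lambda\to0$. The proof is by majorants and is uniform in the additional holomorphic parameter $b$.

2. *Splitting for the standard map* (Gelfreich [Ge]). For $b=0$, the Lazutkin invariant of the primary homoclinic point on $X=\pi$ is $4\pi\lambda^{-2}e^{-\pi^2/\lambda}(\omega_0+o(1))$, where $\omega_0\ne0$.

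**Proof of Theorem 3.** Near each saddle use the energy $h=\int_0^{uv}\nu$. Use the time $t=(\log u)/\nu$ on the outgoing side and $t=-(\log v)/\nu$ on the incoming side. In these coordinates $f(t,h)=(t+\lambda,h)$. A passage near the saddle preserves $h$ and, modulo $\lambda$, adds $\log h+O((|h|+|b|)|\log h|)$ to $t$.

The pendulum separatrix is holomorphic for $|\operatorname{Im}t|<\pi/2$. Iterating $f$ about $C/\lambda$ times along it, we obtain a transition from $O_0$ to $O_1$ of the form
$$(t,h)\mapsto\big(t+\tau(t,h,b),\ h+\Theta(t,h,b)\big).$$
The functions $\tau,\Theta$ are $\lambda$-periodic in $t$. They are holomorphic and uniformly bounded for $|\operatorname{Im}t|\le0.49\pi$ and $|h|,|b|\le c$, and $\Theta\to4b$ as $\lambda\to0$. Their $k$-th Fourier coefficients are thus $O(e^{-0.98\pi^2|k|/\lambda})$.

Let $A$ be the amplitude of the first harmonic of $\Theta(\cdot,0,0)$. The Lazutkin invariant is $\pm\lambda\,\partial_t\Theta$ at the homoclinic point. Therefore
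$$e^{-1.01\pi^2/\lambda}\le A\le Ce^{-0.98\pi^2/\lambda}.$$

The transition is symplectic, so its flux
$$\rho(b)=\lambda^{-1}\int_0^\lambda\Theta\,(1+\partial_t\tau)\,dt$$
does not depend on $h$. Exactness of the standard map gives $\rho(0)=0$. Hence $\rho(b)=\rho_1b+O(b^2)$, with $\rho_1=4+o(1)$.

Let $|h|,|b|\le A^{0.9}$ and $\operatorname{Im}t=O(\lambda)$, and put $\phi=2\pi t/\lambda+\text{const}$. The Fourier bounds and Cauchy's inequality give
$$\Theta=\rho_1b+A\sin\phi+o(A),\qquad\tau=\text{const}+o(\lambda).$$
By the symmetry $X\mapsto X+2\pi$, the transition from $O_1$ to $O_0$ is the same with $b$ replaced by $-b$. One full turn around the cylinder is therefore given by
$$h_1=h+\rho_1b+A\sin\phi+o(A),\qquad\phi_1=\phi+\phi_*+\tfrac{2\pi}\lambda\log h_1+o(1),$$
$$h'=h_1-\rho_1b+A\sin\phi_1+o(A),\qquad\phi'=\phi_1+\phi_*+\tfrac{2\pi}\lambda\log h'+o(1),$$
where $\phi_*$ depends only on $\lambda$.

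Choose $h_*$ and $h_{**}$ so that
$$\frac{2\pi A}{\lambda h_*}=\Lambda+O(\lambda),\qquad\frac{2\pi A}{\lambda h_{**}}=\kappa+O(\lambda),$$
and so that $\phi_*+\frac{2\pi}\lambda\log h$ equals $0$ at $h_*$ and $\pi$ at $h_{**}$, modulo $2\pi$. Put $b=(h_{**}-h_*)/\rho_1>0$ and $h=h_*+Ay$. As $\lambda\to0$, the map above converges to (1.1), with $x=\phi$, on compact complex sets. It therefore converges with all derivatives.

Fix such a small $\lambda$, and let $\tilde f$ be the Poincaré map of Proposition 2.1. On the bounded part of the $(\phi,y)$-strip that we use, $\tilde f$ is close to the translation $\phi\mapsto\phi+2\pi$. Conjugate it to this translation by a diffeomorphism close to the identity, chosen on one fundamental domain and extended by the dynamics. Then replace $y$ by the integral of the invariant density, so that the area form is $d\phi\wedge dy$.

A fixed iterate of $\tilde f$ now induces a map $F$ of the quotient annulus, as close to $F_\Lambda$ as we wish. Flowing a fundamental domain for a time depending on $\phi$ closes it up into an annular cross-section of the flow on $\Pi_G$. Its Poincaré map is $F$, so $F$ is exact. Closeness to $F_\Lambda$ is an open condition on $(\mu,G)$. ∎

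## 4. The invariant annulus and its foliations

From now on $F$ is as in Theorem 2. Put
$$I=\kappa y,\quad q=x+\tfrac I2-\tfrac\pi2,\quad p=\pi+(\Lambda+\kappa)y,\quad w=q-p,\quad K=2\Lambda\sin\tfrac I2.$$
This change of variables has constant Jacobian. From (1.1), $y'-y=2\sin(I/2)\sin q+O(\kappa)$ and $q'=q+p'+O(\kappa)$. In the coordinates $(q,w)$ the map is therefore
$$q'=2q-w+K\sin q+O(\Lambda^{-0.1}),\qquad w'=q+O(\kappa),\qquad\partial_wq'=-1+O(\kappa).\tag{4.1}$$
These estimates hold with derivatives up to order nine, and $\nabla K=O(\kappa)$. The inverse map has the same form with $q$ and $w$ interchanged.

Within a bounded $p$-distance of $I=0$ or $I=2\pi$ we have $K=O(\kappa)$. There $F$ is $O(\Lambda^{-0.1})$-close to the twist $(q,p)\mapsto(q+p,p)$. Moser's twist theorem, in the smooth form of [Rü], gives an invariant curve at each end. Let $\mathcal A$ be the annulus between them and $m$ its normalized area. Its unnormalized area is $\asymp\Lambda/\kappa$.

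Put $M=10\Lambda$. Then $\|DF^{\pm1}\|\le M$, and the higher derivatives are $O(M)$. For an orbit $z_j=F^jz$ and $a\le b$ put
$$g(a,b)=\log_M\|DF^{b-a}(z_a)\|,\qquad D(a,b)=b-a-g(a,b).$$
The *deficit* $D$ is nonnegative and superadditive, and it grows by at most $2$ when one step is added.

For $A,B\in SL_2(\mathbb R)$, the most contracted directions of $A$ and $BA$ form an angle at most
$$C\|B\|/(\|A\|\,\|BA\|).\tag{4.2}$$
To see this, apply $BA$ to the vector most contracted by $A$.

The next lemma assembles the finite-time contracted directions of [BC] into one vector field.

**Lemma 4.1.** *There is a vector field $X^s=\partial_w-\varsigma\,\partial_q$ on $\mathcal A$, with $\|\varsigma\|_{C^{3/2}}=o(1)$ as $\Lambda\to\infty$, with the following property. Suppose that $D(0,j)\le j/1000$ at $z$ for $1\le j\le s$. Let $z'$ lie on the integral curve of $X^s$ through $z$, within distance $100$. Then, for $0\le i<j\le s$,*
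$$|z_j'-z_j|\le M^{-j/2},\qquad|g(i,j)(z')-g(i,j)(z)|\le M^{-\max(i,1)/2}.$$

**Proof.** Identify vectors with complex numbers by $dq+i\,dw$. Put $T_j=DF^j\partial_q$ and $\rho_j=(DF^j\partial_w)/T_j$. Then
$$\operatorname{Im}\rho_j=|T_j|^{-2},\qquad\rho_{j+1}-\rho_j=\frac{\beta(z_j)}{T_jT_{j+1}},$$
where $\beta$ is linear in the entries of $DF$.

Let $\chi_j$ be a product of smooth cutoffs which equals one if $|T_l|\ge M^{0.997l}$ for all $l\le j$, and vanishes unless $|T_l|\ge\frac12M^{0.997l}$ for all $l\le j$. Define
$$\varsigma=\chi_1\operatorname{Re}\rho_1+\sum_{j\ge1}\chi_{j+1}\operatorname{Re}(\rho_{j+1}-\rho_j).$$
The first term is $O(M^{-0.997})$, and $O(M^{-0.9})$ in $C^2$. The $j$-th term of the sum is $O(M^{-1.99j})$. Since $\|D^{k+1}F^l\|\le C^lM^{(k+1)(l-1)+1}$ for $k=1,2$, each of its first two derivatives costs at most a factor $M^{1.01j}$. By interpolation the series converges in $C^{3/2}$ and is small.

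Consider a point where $\chi_s=1$, and put $X_j=DF^jX^s$. For $1\le j\le s$,
$$|X_j|=|T_j|\,|\rho_j-\varsigma|\le CM^{-0.99j}.$$
Since $T_l\wedge X_l=1$, expansion in this basis gives
$$\|DF^{j-l}(z_l)\|\le|X_l||T_j|+|T_l||X_j|\le C|T_j|M^{-0.98l}.$$
Also $\|DF^{j-i}(z_i)\|\ge|T_j|M^{-i}$. By the product rule, the derivative of $g(i,j)$ along $X^s$ is at most
$$C\sum_{l\ge i}M^{-0.98+0.02l}\,\|D^2F(z_l)X_l\|\le CM^{-0.9\max(i,1)}.$$
For $l=0$ we used $\partial_wDF=O(\kappa)$, so that $\|D^2F\,X^s\|\le M^{0.01}$. The bound for $i=0$ also holds for the derivative of $\log|T_j|$.

Under the hypothesis of the lemma, (4.2) shows that the direction most contracted by $DF^j(z)$ is close to $\partial_w$. Hence $|T_j|\ge\frac12M^{0.999j}$ at $z$. By continuity $\chi_s=1$ along the whole curve, and the estimates follow by integration. ∎

We call this curve the *stable segment* of $z$. Reversing time gives a field $X^u$ close to $\partial_q$, and *unstable segments*.

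A *cell* is a set $\{2\pi k\le p\le2\pi(k+1)\}$. On a neighborhood of a lifted cell, $X^s$ and $X^u$ have first integrals $\xi$ and $\zeta$ that are $C^{3/2}$-close to $q$ and $w$. The area is $\varrho\,d\xi\,d\zeta$, with $\varrho=1+o(1)$ in $C^{1/2}$. For each cell $R$ we fix a $(\xi,\zeta)$-rectangle $\hat R$ of side $20$ containing it.

## 5. Cancellations

Let $\mathcal C_\ell$ be the set of $z\in\mathcal A$ at which some unit vector $U$ satisfies both inequalities $|DF^{\pm\ell}(z)U|\le M^{-(1-4\delta_1)\ell}$.

**Proposition 5.1.** *There are absolute constants $\delta_1\in(0,10^{-2})$, $\gamma>0$ and $\ell_1\ge3/\gamma$ such that $m(\mathcal C_\ell)\le M^{-\gamma\ell}$ for all $\ell\ge\ell_1$ and all large $\Lambda$.*

### 5.1. The local estimate

Choose $T\in\{\partial_q,\partial_w\}$ with $|T\wedge U|\ge1/\sqrt2$. We work on a line in the direction $T$, with parameter $\theta$. Rescale $U$ to the form $U^0+\mathcal RT$, where $U^0$ is the other coordinate vector, signed so that $T\wedge U^0=1$. Subscripts denote images under $DF^j$.

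Put $\nu=0.999$. Following [OA], call $j\ge2$ *good* if
$$|T_l|\le M^{-\nu(j-l)}|T_j|\quad(0\le l\le j),\qquad|T_{j+1}|\ge M^\nu|T_j|,$$
$$|U_{j+2}|\le M^{-\nu}|U_{j+1}|\le M^{-2\nu}|U_j|.$$
Good backward indices are defined using $F^{-1}$. A forward index $j_+$ and a backward index $j_-$, both good, are *matched* if $L_\pm=|T_{\pm j_\pm}|$ differ by a factor at most $M^{1/2}$. Put $L=\max L_\pm$.

**Lemma 5.2.** *Let $j_\pm$ be matched at $\theta_*$. The points with $|\theta-\theta_*|\le1/L$ at which both indices are good, for some common $U$, are covered by $N$ intervals of length $M^{-\gamma_0}/L$. The constants $N$ and $\gamma_0>0$ are absolute.*

**Proof.** *(a) One side.* Write $j=j_+$ and $s=L_+(\theta-\theta_*)$. Suppose first that $F$ is holomorphic, with the same derivative bounds on complex unit balls.

We claim that, for $i\le j$, $T_i(s)=T_i(0)+o(|T_i(0)|)$ on the disc $|s|\le r_i=M^{0.99(j-i+1)}$. The claim for smaller indices gives $|z_k(s)-z_k(0)|\le2r_iM^{-\nu(j-k)}$ for $k<i$. Hence
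$$|T_i(s)-T_i(0)|\le C\sum_{k<i}M^{i-k}r_iM^{-2\nu(j-k)}L_+\le CL_+r_iM^{1-2\nu(j-i+1)}.$$
Since $|T_i(0)|\ge L_+M^{i-j}$, this proves the claim.

By Cauchy's inequality, on $|s|\le1$ the function $q_j(s)$ is $O(M^{-1.9})$-close in $C^1$ to a quadratic polynomial $x_+(s)$. Moreover $|x_+'(0)|=1+o(1)$ and $x_+''=O(M^{-0.99})$.

For $i<j$ let $\eta_i$ be the unit covector dual to $T_i(0)$, and let $\eta_j=dq$. Put $R_i=-\eta_i(U_i^0)/\eta_i(T_i)$, so that $R_0=0$. Then
$$R_i-R_{i-1}=\pm\frac{\eta_{i-1}\wedge(\eta_i\circ DF(z_{i-1}))}{\eta_{i-1}(T_{i-1})\,\eta_i(T_i)}.$$
On the disc of radius $r_i$ this is $O(L_+^{-2}M^{2(j-i+1)})$. Summing the bounds for the sixth derivatives, we find that on $|s|\le1$ the function $R_j$ is a polynomial of degree five up to $O(L_+^{-2}M^{-3})$.

For a $C^{10}$ map, the claim holds on the real interval $|s|\le1$ by the same proof. To bound derivatives at a point of this interval, replace $F$ at each point of its orbit by the Taylor polynomial of degree eight. This does not change the derivatives being estimated, so the conclusions remain valid.

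*(b) A relation at good points.* Put $t_i=dq(T_i)$ and $u_i=dq(U_i)$. At a good point, (4.1) and $T_j\wedge U_j=1$ give $|U_j|\le C/L_+$ and $|u_{j+1}|\le CM^{-2\nu}/L_+$. They also give
$$t_{j+1}=t_j\big(2+K\cos q_j+O(\Lambda^{-0.1})\big),\qquad|2+K\cos q_j|\ge cM^\nu,$$
$$\mathcal R=R_j+\frac{1+O(\kappa)}{t_jt_{j+1}}+\frac{u_{j+1}}{t_{j+1}}.$$
The backward side gives a second formula for $\mathcal R$. Its middle term has the opposite sign, because $q$ and $w$ are interchanged.

Assume $L=L_+$, the other case being symmetric, and express both sides in the variable $s$. Let $K_\pm\in[cM^\nu,M]$ and $t_\pm$ be the values of $K$ and $t_j$ on the two sides at $\theta_*$. Put
$$\alpha_\pm=\frac1{K_\pm t_\pm^2},\qquad W_\pm(s)=\Big(\frac{x_\pm'(s)}{x_\pm'(0)}\Big)^2\Big(\cos x_\pm(s)+\frac2{K_\pm}\Big).$$
Subtract the two formulas for $\mathcal R$ and multiply by $W_+W_-$. For a fixed polynomial $Q$ of degree at most five, the entire function
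$$f=QW_+W_-+\alpha_+W_-+\alpha_-W_+$$
satisfies, at all good points,
$$|f|\le CM^{-1.09}(\alpha_++\alpha_-).\tag{5.1}$$

*(c) The relation is not an identity.* Let $\|f\|$ be the supremum of $|f|$ on the complex disc $|s|\le21$. We show that
$$\|f\|\ge cM^{-1.01}(\alpha_++\alpha_-).\tag{5.2}$$
Note that $f=\alpha_+W_-$ at the zeros of $W_+$, and that $\alpha_-\le CM^{1.001}\alpha_+$. Changing signs, assume that $x_\pm$ are increasing.

Suppose $x_-'(0)\le0.9$. Between the two zeros of $W_+$ adjacent to $s=0$, the function $x_-$ varies by at most $0.91\pi$. Since $|W_-(0)|\ge cM^{-0.001}$, we have $|W_-|\ge cM^{-0.001}$ at one of these zeros. This gives (5.2).

Suppose $x_-'(0)>0.9$. Then $\alpha_-\le CM^{0.001}\alpha_+$. Take four consecutive zeros $s_n$ of $W_+$ in $[-20,20]$. We may assume $|W_-(s_n)|\le c_0/M$ at all four, with $c_0$ small, since otherwise (5.2) holds.

The zeros of $\cos x+2/K$ are $\pi/2+n\pi+(-1)^n\arcsin(2/K)$. So, for a fixed integer $k$,
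$$(x_+-x_-)(s_n)+k\pi=(-1)^n\Big(\arcsin\frac2{K_+}-(-1)^k\arcsin\frac2{K_-}\Big)+O(c_0/M).$$
If $k$ were odd, a quadratic polynomial would change sign three times. Hence $k$ is even. Then $W_+'(s_1)$ and $W_-'(s_1)$ have the same sign and modulus at least $c$.

Since $Q$ has bounded degree, $\|Q\|\le C(\|f\|+\alpha_++\alpha_-)$. Therefore
$$|f'(s_1)|\ge c(\alpha_++\alpha_-)-C\|f\|/M,$$
and Cauchy's inequality gives (5.2).

*(d) Covering.* After its linear parameters $Q,\alpha_\pm$ are normalized, $f$ belongs to a fixed family of entire functions which depends holomorphically on finitely many bounded parameters. For such a family the suprema on any two fixed concentric discs are comparable, uniformly in the parameters. This is the Bernstein inequality for analytic families [FY, RY].

By Cartan's lemma, the set $\{|s|\le1:|f|\le M^{-0.07}\|f\|\}$ is then covered by $N$ intervals of length $M^{-\gamma_0}$. By (5.1) and (5.2) it contains the good points. ∎

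**Proof of Proposition 5.1.** At a point of $\mathcal C_\ell$ we have $|T_j||U_j|\ge1$. So the sequences $\log_M|T_j|$ and $-\log_M|U_j|$, whose increments are at most one, rise by at least $(1-4\delta_1)\ell-1$ in $\ell$ steps. By Pliss's lemma, for small $\delta_1$ and large $\ell$, all but $\ell/100$ indices on each side are good.

For each good $j_+\le\ell/2$ there is an index $j_-$ with $|\log_ML_+-\log_ML_-|\le1/2$. A bad $j_-$ serves at most two good indices $j_+$. Keeping every third matched pair, we obtain at least $\ell/10$ pairs whose scales satisfy $L_{k+1}\ge M^2L_k$.

Record the indices of these pairs and the numbers $\log_ML_k$, rounded up to multiples of $\gamma_0/2$. There are at most $C^\ell$ records. Fix one, and divide the line at level $k$ into intervals whose length is the rounded value of $1/L_k$.

By Lemma 5.2, inside each interval of level $k$, the intervals of level $k+1$ that meet the points with this record occupy a proportion at most $CM^{-\gamma_0/2}$. Multiply over $k$, sum over the records, and integrate over the lines. ∎

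### 5.2. Joining two intervals

**Lemma 5.3.** *Let $a\le t\le b$, $\ell\ge\ell_1$ and $z_t\notin\mathcal C_\ell$. Suppose that every interval $[t,t+s]$ or $[t-s,t]$ in $[a,b]$ with $s\ge\ell$ has deficit at most $\delta_1s$. Then*
$$D(a,b)\le D(a,t)+D(t,b)+2\ell.$$
*The hypothesis on deficits holds, in particular, if $D(a,t),D(t,b)\le\delta_1\ell$.*

**Proof.** This is trivial if $t-a\le\ell$ or $b-t\le\ell$. Otherwise let $U(s)$ be the unit vector most contracted by $DF^s(z_t)$.

If the conclusion fails, the angle between $U(b-t)$ and $U(a-t)$ is $O(M^{-2\ell})$. Summing (4.2) over $s\ge\ell$ on both sides, the angle between $U(\ell)$ and $U(-\ell)$ is $O(M^{-2(1-\delta_1)\ell+\delta_1})$. The vector $U(\ell)$ then shows that $z_t\in\mathcal C_\ell$, a contradiction. ∎

## 6. Orbits that avoid the boundary layers

Fix
$$\delta_2=\delta_1^2/100,\qquad\delta_3=\delta_1\delta_2/100,\qquad\epsilon=\delta_3/100,\qquad n_*=\lceil10/\epsilon\rceil.$$
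Let $I_0>0$ be small, and let $Z$ be the union of the cells contained in $\{I_0\le I\le2\pi-I_0\}$. Near $Z$ we have $K\asymp M$.

From now on $\Lambda$ is large depending on $I_0$. Constants written $C,c$ depend on neither $I_0$ nor $\Lambda$.

### 6.1. Bounded times

A time $j$ is *critical* if $|\cos q_j|<M^{-\epsilon}$.

**Lemma 6.1.** *Fix $n$.*

*(a) On a unit segment in the direction $\partial_q$ near $Z$, the points with a critical time in $[0,n]$ have length $o(1)$. The same holds for the direction $\partial_w$ and the times $[-n,-1]$.*

*(b) The points of $Z$ with more than $n_*$ critical times in $[-n,n]$ have measure at most $M^{-1.7}$.*

**Proof.** On a unit segment in the direction $\partial_q$, prescribe $|\cos q_j|\asymp M^{-d_j}$ with $d_j\le0.9$ for $0\le j<t$, and $|\cos q_t|\le M^{-d_t}$. The images stay close to the direction $\partial_q$, and step $j$ stretches them by a factor $\asymp M^{1-d_j}$.

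The image of a piece of length $M^{-d_j}$ meets $O(\max(1,M^{1-2d_j}))$ of the intervals prescribed for $q_{j+1}$. So the prescribed set has length
$$O\Big(M^{-d_t}\prod_{j<t}M^{-\min(d_j,1-d_j)}\Big).$$
There are $O(\log^tM)$ dyadic choices of the $d_j$. Applying this at the first critical time proves (a).

Call a time *deep* if $|\cos q_j|<M^{-0.9}$. Suppose that $t'<t$ are consecutive deep times. Then $w_{t'+1}$ lies in a set of relative measure $O(M^{-0.9})$. The estimate above, started at time $t'+1$, gives a second such factor. The total is $M^{-1.8+o(1)}$.

If there is at most one deep time, some block without deep times contains at least $n_*/2-1$ critical times. Each contributes a factor $M^{-\epsilon}$. This proves (b). ∎

An orbit segment near $Z$ with no critical times has deficit at most $2\epsilon$ times its length. Suppose that a segment near $Z$ has at most $n_*$ critical times and avoids all $\mathcal C_\ell$ with $\ell\ge\ell_1$. Splitting it at the critical times and applying Lemma 5.3 inductively gives
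$$D(a,b)\le2\epsilon(b-a)+D_*,\tag{6.1}$$
with an absolute constant $D_*\ge\ell_1$. Put
$$\ell_2=\lceil2D_*/\delta_1\rceil,\qquad n_0=\lceil100(D_*+\ell_2)/\delta_3\rceil,$$
$$n_1=3(n_*+1)n_0,\qquad n_2=100n_1,\qquad n_3=\lceil100n_2/\delta_2\rceil.$$

Divide each cell into equal $(q,p)$-squares of side about $M^{-10n_0}$. We call these squares the *grid*. A point $z\in Z$ is *calm* if:

1. it has at most $n_*$ critical times in $[-n_3,n_3]$;
2. $z_i\notin\mathcal C_\ell$ whenever $\ell\ge\ell_1$ and $|i|\le n_3\ell$;
3. the distance from $z_i$ to the grid lines exceeds $M^{-|i|/4}$ whenever $|i|\ge n_2/2$.

By Lemma 6.1 and Proposition 5.1, the points of $Z$ that are not calm have measure at most $M^{-1.6}$. At a calm point, (6.1) holds on all subintervals of $[-n_3,n_3]$.

### 6.2. One-sided and two-sided losses

Let $Y$ be either $Z$ or $\mathcal A$, and fix a horizon $n\ge n_0$. A time interval is *admissible* if its length is at most $n$ and the orbit stays in $Y$ during it.

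Let $B_n^+(\delta)$ be the set of points having an admissible interval $[0,s]$ with $s\ge n_0$ and $D(0,s)>\delta s$. Define $B_n^-(\delta)$ using the intervals $[-s,0]$. Put
$$\pi_n=\max_\pm m\big(B_n^\pm(\delta_3/2)\big).$$
By (6.1), for $n\le n_3$ the sets $B_n^\pm(\delta_3/2)$ contain no calm point. We say that a time $t$ belongs to a set if $z_t$ does.

**Lemma 6.2.** *Let $\mathcal S$ be the union of $B_n^+(\delta_2)\cap B_n^-(\delta_2)$ and the set of points of $Y$ that are not calm. Then $\pi_{n+1}\le C\,m(\mathcal S)$.*

**Proof.** Call $t$ *safe* if, for every $s\ge0$, at most a proportion $\delta_2$ of the times in $[t-s,t+s]$ belong to $\mathcal S$. By the maximal ergodic inequality, the unsafe points have measure at most $Cm(\mathcal S)$. A safe time in an admissible interval is calm.

We claim that $D(t,t+s)\le\delta_1s$ if $t$ is safe, $[t,t+s]$ is admissible and $s\ge\ell_2$. For $s\le n_3$ this follows from (6.1).

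For $s>n_3$, let $t_1$ be the first time in $[t,t+s]$ outside $B_n^+(\delta_2)$, or $t+s$ if there is none. Let $t_2$ be the last time in $[t,t_1)$ outside $B_n^-(\delta_2)$, or $t$ if there is none. Then $D(t_1,t+s)$ and $D(t,t_2)$ are at most $\delta_2s+n_0$.

All times strictly between $t_2$ and $t_1$ lie in $\mathcal S$, so there are at most $\delta_2(2s+1)$ of them. Hence $D(t,t_1)\le7\delta_2s$. Apply Lemma 5.3 at $t_1$ with $\ell=\lceil7\delta_2s/\delta_1\rceil$, which is allowed since $t$ is calm. This proves the claim. The same argument applies backward in time.

By the claim and Lemma 5.3, cutting an admissible interval at a safe time costs at most $2\ell_2$ in deficit. Let $[0,s]$ be admissible, with $s\ge n_0$. Cut it at all safe multiples of $n_0$, and let $k$ be the number of unsafe multiples in it.

Use (6.1) on the pieces of length at most $n_0$ that start at a safe time. The other pieces have total length at most $2n_0k$. We obtain
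$$D(0,s)\le\delta_3s/8+2n_0k.$$
So $D(0,s)>\delta_3s/4$ forces a proportion at least $\delta_3/32$ of the multiples of $n_0$ in $[0,s]$ to be unsafe. The maximal inequality for $F^{n_0}$ gives $m(B_n^\pm(\delta_3/4))\le Cm(\mathcal S)$.

Finally, $B_{n+1}^\pm(\delta_3/2)\subset B_n^\pm(\delta_3/4)$, since one step adds at most $2$ to the deficit. ∎

**Proposition 6.3.** *For $Y=Z$ we have $\pi_n\le M^{-1.5}$ for all $n$.*

**Proof.** Let $z\in B_n^+(\delta_2)\cap B_n^-(\delta_2)$ be calm. Let $s_\pm$ be the shortest lengths at which the two losses occur. By (6.1), $s_\pm>n_3$. Choose $|t|\le n_1$ with no critical time in $[t-n_0,t+n_0+1]$.

Lemma 4.1 applies at $z_{t+1}$ up to the time $s_+$. Its hypothesis follows, for lengths up to $n_0$, from the choice of $t$. For lengths up to $n_3/2$ it follows from (6.1), and beyond that from the minimality of $s_+$.

Let $z'$ lie on the stable segment of $z_{t+1}$. By condition 3, its orbit stays in $Z$ from its $n_2$-th iterate until the time corresponding to $s_+$. On that interval its deficit exceeds $\delta_2s_+/2$. Thus the stable segment of $z_{t+1}$ lies in
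$$E^+=F^{-n_2}B_n^+(\delta_3/2).$$
Likewise the unstable segment of $z_t$ lies in $E^-=F^{n_2}B_n^-(\delta_3/2)$.

Suppose $z_t$ lies in the cell $R$ and $z_{t+1}$ in the cell $R'$. The label $\zeta(z_t)$ then lies in a set of length at most $C|E^-\cap\hat R|$, where $|\cdot|$ denotes unnormalized area. The label $\xi(z_{t+1})$ lies in a set of length at most $C|E^+\cap\hat R'|$.

At noncritical points of $R\cap F^{-1}R'$, the map $(\zeta,\xi\circ F)$ has bounded multiplicity and Jacobian at least $M^{1-2\epsilon}$. Summing over $R$, $R'$ and $t$ gives
$$m\big(B_n^+(\delta_2)\cap B_n^-(\delta_2)\big)\le M^{-1.6}+CM^{2\epsilon-1}\frac\Lambda\kappa\,\pi_n^2.$$
By Lemma 6.2, $\pi_{n+1}\le C(M^{-1.6}+M^{1.2}\pi_n^2)$. Since $\pi_{n_0}\le M^{-1.6}$, the proposition follows by induction. ∎

Let $\mathcal B$ consist of the points of $Z$ that are not calm, together with the sets $B_n^\pm(\delta_3/2)$ for $Y=Z$ and all $n$. We have shown that
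$$m(\mathcal B)\le3M^{-1.5}=o(\kappa).\tag{6.2}$$

## 7. The influence of the boundary layers

From now on $Y=\mathcal A$. All estimates in this section are uniform in the horizon $n$.

**Proposition 7.1.** $m\big(B_n^+(\delta_2)\cap B_n^-(\delta_2)\big)\le C\big(\pi_n^2+I_0^{1/4}\big)$.

### 7.1. A submartingale

Put $Z'=\{2I_0\le I\le2\pi-2I_0\}$. Orbits starting in or near $Z'$ stay in $Z$ for at least $c/\kappa$ steps in both time directions.

Let $\tau$ be the first nonnegative time outside $Z$. Let $\Psi$ equal $0$ below $\delta_3$, equal $1$ above $2\delta_3$, and be linear in between. Define
$$\psi(z)=\Psi\Big(\max_{\tau<s\le n}\frac{D(\tau,s)}s\Big),$$
with $\psi=0$ if $\tau\ge n$. Define $\psi^-$ in the same way for $F^{-1}$.

Applying $F$ to a point of $Z$ lowers both $\tau$ and $s$ by one. Also $D(\tau,s)\le D(0,s)$. Hence
$$\psi\circ F\ge\psi\ \text{ on }Z,\qquad\int\psi\,dm\le\pi_n+CI_0.\tag{7.1}$$

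**Lemma 7.2.** *Let $z\in Z'\setminus\mathcal B$.*

*(a) If $z\in B_n^+(\delta_2)$, then $\psi(z)=1$.*

*(b) If $D(0,j)\le j/1000$ for $j\le n_0$, then $\psi$ varies by at most $M^{-2}$ along the stable segment of $z$.*

**Proof.** Let $s^*$ be the first $s\in(\tau,n]$ with $D(\tau,s)\ge2\delta_3s$, or $n$ if there is none. Since $z\notin\mathcal B$, we have $D(0,j)\le\delta_3j$ for $n_0\le j\le\tau$.

For $\tau<j\le s^*$, both $D(0,\tau)$ and $D(\tau,j)$ are at most $3\delta_3j$. Lemma 5.3 at the time $\tau$ gives $D(0,j)\le\delta_2j$. If $z\in B_n^+(\delta_2)$, it follows that $s^*<n$, so $\psi(z)=1$.

In (b), Lemma 4.1 applies up to the time $s^*$. By condition 3, $\min(\tau,n)$ is constant on the stable segment. For $s\le s^*$, the deficit $D(\tau,s)$ varies on it by at most $M^{-\tau/2}$. Either $s^*=n$, or the threshold $2\delta_3$ has been reached at $s^*$. In both cases (b) follows. ∎

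The *itinerary* of $z$ is the list of grid squares visited by $z_0,z_{-1},\dots$ until the backward orbit first leaves $Z$. Let $h$ be the conditional expectation of $\psi$ given the itinerary.

For $z\in Z'$, the itinerary of $Fz$ contains that of $z$. So if $\varphi\ge0$ is a bounded function of the itinerary supported in $Z'$, then (7.1) gives
$$\int\varphi\,(h\circ F)\,dm=\int\varphi\,(\psi\circ F)\,dm\ge\int\varphi\,h\,dm.\tag{7.2}$$

### 7.2. A local Poincaré inequality

Group the cells into consecutive *bands* $A_k$ whose heights in $p$ lie between $K/20$ and $K/10$. Then $m(A_k)\asymp\kappa\sin(I/2)$, and one step of $F$ crosses a bounded number of bands. Let $A_k^*$ be the union of the bands within a large fixed distance of $A_k$. Put
$$e=|h\circ F-h|+1_{\mathcal B}+M^{-2}.$$

**Lemma 7.3.** *There are numbers $h_k\in[0,1]$ such that, for all bands in $Z'$,*
$$\int_{A_k}|h-h_k|\,dm+m(A_k)\,|h_{k+1}-h_k|\le C\int_{A_k^*}e\,dm.$$

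**Proof.** In this proof integrals are taken with respect to unnormalized area. Let $\mathcal G$ be the set of points with no critical time in $[-n_0,-1]$.

*One cell.* Fix a cell $R$, and divide both sides of $\hat R$ into intervals of length about $M^{-3n_0}$. Let $\Xi$ be the union of those $\xi$-intervals that contain the label of a point with no critical time in $[0,n_0]$. Let $\mathcal U$ be the union of those $\zeta$-intervals that contain the label of a point of $\mathcal G$.

By Lemma 6.1(a), $\Xi$ and $\mathcal U$ fill all but $o(1)$ of the sides. By Lemma 4.1 and continuity, every point with $\xi\in\Xi$ satisfies the hypothesis of Lemma 7.2(b). Every point with $\zeta\in\mathcal U$ satisfies its backward version.

Let $\Xi_1\subset\Xi$ and $\mathcal U_1\subset\mathcal U$ be the labels of the leaves in $\hat R$ that are not contained in $\mathcal B$. The discarded labels have length at most $C|\mathcal B\cap\hat R|$. For $\xi\in\Xi_1$, the function $\psi$ depends only on $\xi$, up to $M^{-2}$.

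Put $h_-=h\circ F^{-n_2}$. This is a function of the itinerary. For $\zeta\in\mathcal U_1$, Lemma 4.1 and condition 3 show that $h_-$ is a function $H(\zeta)$ of $\zeta$ alone.

Let $h_R$ be a median of $H$ on $\mathcal U_1$. Put $\sigma(u)=\operatorname{sign}(u-h_R)$, with $\sigma(h_R)\in[-1,1]$ chosen so that $\int_{\mathcal U_1}\sigma(H)\,d\zeta=0$. Consider the test function
$$\varphi=\sigma(h_-)\,1_\Xi(\xi)\,1_{\mathcal U}(\zeta)/\varrho.$$
Up to $O(M^{-2})$ in $L^1$, the factor $1_\Xi1_{\mathcal U}/\varrho$ is constant on grid squares. Hence $\int h\varphi=\int\psi\varphi+O(M^{-2})$.

In the coordinates $(\xi,\zeta)$ the density $\varrho$ cancels and the integrals factor. Up to errors $O(|\mathcal B\cap\hat R|+M^{-2})$, we obtain
$$\int\psi\varphi=0,\qquad\int h_-\varphi=|\Xi|\int_{\mathcal U_1}|H-h_R|\,d\zeta.$$
The difference between $\int h_-\varphi$ and $\int h\varphi$ is at most $C\int_{\hat R}|h-h_-|$. It follows that
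$$\int_{R\cap\mathcal G}|h-h_R|\le C\int_{\hat R}\big(|h-h_-|+1_{\mathcal B}+M^{-2}\big).\tag{7.3}$$
Summed over the cells of a band, the right side is at most $C\int_{A_k^*}e$.

*Different cells.* Let $R,R'\subset A_k\cup A_{k+1}$. There is an interval of values of $q$, of length $c/K$ and with $|\cos q|\ge1/2$, over which a unit segment of $R$ in the direction $\partial_w$ is mapped into $R'$. By Lemma 6.1(a), the set of $z\in R\cap\mathcal G$ with $Fz\in R'\cap\mathcal G$ has area at least $c/K$.

Over this set integrate the inequality
$$|h_R-h_{R'}|\le|h-h_R|+|h\circ F-h|+|h\circ F-h_{R'}|,$$
and sum over $R,R'$. By (7.3),
$$K^{-1}\sum_{R,R'}|h_R-h_{R'}|\le C\int_{A_k^*}e.$$
Let $h_k$ be the average of $h_R$ over the cells of $A_k$, whose number is $\asymp K$. We obtain the lemma with $A_k\cap\mathcal G$ in place of $A_k$ in the first integral.

Finally, every calm point enters $\mathcal G$ within $n_1$ steps. Comparing $h$ at the point with $h$ at that iterate removes the restriction to $\mathcal G$, after $A_k^*$ is enlarged. ∎

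### 7.3. The energy estimate

**Lemma 7.4.** $\displaystyle\int\Big|h-\int\psi\,dm\Big|\,dm\le CI_0^{1/4}$.

**Proof.** The argument is a discrete form of Caccioppoli's inequality. Let $\chi$ take a constant value $\chi_k\in[0,1]$ on each band, with $|\chi_{k+1}-\chi_k|\le C\kappa$. We take $\chi=0$ when $I$ is within $3I_0$ of $0$ or $2\pi$, and $\chi=1$ when it is more than $4I_0$ from both. This is possible because each of the two transition regions contains $\asymp1/\kappa$ bands.

Apply (7.2) with $\varphi=\chi^2h$. It gives
$$\mathcal E:=\int\chi^2(h\circ F-h)^2\,dm\le\int(\chi^2\circ F^{-1}-\chi^2)\,h^2\,dm.$$

Let $\lambda_k$ be the oscillation of $\chi^2$ on $A_k^*$. Then $\lambda_k\le C\kappa(\chi+\kappa)$ on $A_k^*$, and $\lambda_k=0$ outside a union of bands of measure $CI_0$.

Let $\bar h$ equal $h_k$ on $A_k$. By Lemma 7.3, replacing $h$ by $\bar h$ in the last integral costs at most $C\sum_k\lambda_k\int_{A_k^*}e\,dm$.

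Let $1_{>k}$ be the indicator of the part of $\mathcal A$ above $A_k$. By invariance of area, $\int(1_{>k}\circ F-1_{>k})\,dm=0$. Summation by parts therefore gives
$$\int(\chi^2\circ F^{-1}-\chi^2)\,\bar h^2\,dm=\sum_k(h_{k+1}^2-h_k^2)\int(\chi^2-\chi_k^2)(1_{>k}\circ F-1_{>k})\,dm.$$
By Lemma 7.3 this is also at most $C\sum_k\lambda_k\int_{A_k^*}e\,dm$.

The Cauchy–Schwarz inequality and (6.2) now give
$$\mathcal E\le C\kappa I_0^{1/2}\mathcal E^{1/2}+C\kappa^2I_0+o(\kappa^2).$$
Hence $\mathcal E\le C\kappa^2I_0$.

Sum Lemma 7.3 over the bands on which $\sin(I/2)\ge I_0^{1/2}$. Using (6.2) again,
$$\sum_k|h_{k+1}-h_k|\le C\int_{\sin(I/2)\ge I_0^{1/2}/2}\frac{e\,dm}{\kappa\sin(I/2)}\le C\kappa^{-1}\mathcal E^{1/2}I_0^{-1/4}+o(1)\le CI_0^{1/4}.$$
On these bands $\int|h-\bar h|\,dm=o(1)$, and their complement has measure at most $CI_0^{1/2}$. So $h$ is within $CI_0^{1/4}$ of a constant in $L^1$. Since $\int h\,dm=\int\psi\,dm$, the lemma follows. ∎

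**Proof of Proposition 7.1.** By Lemma 7.2(a), its backward version and (6.2), the measure to be estimated is at most $\int_{Z'}\psi\psi^-dm+CI_0$.

In each rectangle $\hat R$, the function $\psi$ depends only on $\xi$ and $\psi^-$ only on $\zeta$, up to $M^{-2}$. This holds outside a set of leaves of total area $o(1)+C|\mathcal B\cap\hat R|$. Therefore, with respect to unnormalized area,
$$\int_{\hat R}\psi\psi^-\le C\int_{\hat R}\psi\int_{\hat R}\psi^-+o(1)+C|\mathcal B\cap\hat R|.$$
The rectangle $\hat R$ is covered by a bounded number of cells, and on each cell $\psi$ and $h$ have the same integral. Sum over $R$ and use Lemma 7.4:
$$\int_{Z'}\psi\psi^-dm\le C\int\psi\,dm\int\psi^-dm+CI_0^{1/4}.$$
The proposition follows from (7.1) and its backward version. ∎

## 8. Summing up

**Proof of Theorem 2.** Take $Y=\mathcal A$. The points that are not calm have measure at most $CI_0$. Lemma 6.2 and Proposition 7.1 give
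$$\pi_{n_0}\le C_1I_0^{1/4},\qquad\pi_{n+1}\le C_1\big(I_0^{1/4}+\pi_n^2\big),$$
where $C_1$ is independent of $n$, $I_0$ and $\Lambda$.

Choose $I_0$ so that $4C_1^2I_0^{1/4}\le1$ and $2C_1I_0^{1/4}\le\eta$, and then take $\Lambda$ large. By induction, $\pi_n\le2C_1I_0^{1/4}\le\eta$ for every $n$.

The sets $B_n^+(\delta_3/2)$ increase with $n$. Outside their union, which has measure at most $\eta$, we have $\|DF^s(z)\|\ge M^{(1-\delta_3)s}$ for all $s\ge n_0$. The upper Lyapunov exponent there exceeds $\frac12\log\Lambda$. ∎

**Proof of Theorem 1.** Choose $\Lambda$ and a neighborhood of $F_\Lambda$ by Theorem 2. Then choose $\mu_0$ and the open sets of values of $G$ by Theorem 3.

The orbits through $\mathcal A$ fill a compact collision-free region bounded by two invariant tori. The return time to $\mathcal A$ is bounded above and below. So a positive exponent for $F$ gives a positive exponent for the flow, and Pesin's formula gives positive entropy. Integration over $G$ gives a set of positive measure in the four-dimensional phase space. ∎

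## References

[BC] M. Benedicks, L. Carleson, The dynamics of the Hénon map, *Ann. of Math.* 133 (1991), 73–169.

[BT] P. Berger, D. Turaev, On Herman's positive entropy conjecture, *Adv. Math.* 349 (2019), 1234–1288.

[Ch] B. V. Chirikov, A universal instability of many-dimensional oscillator systems, *Phys. Rep.* 52 (1979), 263–379.

[DL] V. Donnay, C. Liverani, Potentials on the two-torus for which the Hamiltonian flow is ergodic, *Comm. Math. Phys.* 135 (1991), 267–302.

[FS] E. Fontich, C. Simó, The splitting of separatrices for analytic diffeomorphisms, *Ergodic Theory Dynam. Systems* 10 (1990), 295–318.

[FY] J.-P. Françoise, Y. Yomdin, Bernstein inequalities and applications to analytic geometry and differential equations, *J. Funct. Anal.* 146 (1997), 185–205.

[GMP] M. Garrido, P. Martín, J. Paradela, Parabolic saddles and Newhouse domains in celestial mechanics, *Comm. Math. Phys.* 406 (2025), article 173.

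[Ge] V. G. Gelfreich, A proof of the exponentially small transversality of the separatrices for the standard map, *Comm. Math. Phys.* 201 (1999), 155–216.

[GK] A. Gorodetski, V. Kaloshin, On the Hausdorff dimension of oscillatory motions in three-body problems, arXiv:2610.25750.

[GMS] M. Guardia, P. Martín, T. M. Seara, Oscillatory motions for the restricted planar circular three body problem, *Invent. Math.* 203 (2016), 417–492.

[Kn] A. Knauf, Ergodic and topological properties of Coulombic periodic potentials, *Comm. Math. Phys.* 110 (1987), 89–112.

[LS] J. Llibre, C. Simó, Oscillatory solutions in the planar restricted three-body problem, *Math. Ann.* 248 (1980), 153–184.

[Mo] J. Moser, *Stable and Random Motions in Dynamical Systems*, Princeton University Press, 1973.

[OA] OpenAI, Positive metric entropy for the standard map at large parameters, preprint (2026), github.com/openai/math.

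[Pe] Ya. B. Pesin, Characteristic Lyapunov exponents and smooth ergodic theory, *Russian Math. Surveys* 32 (1977), no. 4, 55–114.

[Pt] T. Y. Petrosky, Chaos and cometary clouds in the solar system, *Phys. Lett. A* 117 (1986), 328–332.

[RY] N. Roytwarf, Y. Yomdin, Bernstein classes, *Ann. Inst. Fourier* 47 (1997), 825–858.

[Rü] H. Rüssmann, Kleine Nenner I: Über invariante Kurven differenzierbarer Abbildungen eines Kreisringes, *Nachr. Akad. Wiss. Göttingen Math.-Phys. Kl. II* (1970), 67–105.

[Sl] S. Slijepčević, Positivity of metric entropy of the standard map at large parameters, arXiv:2611.09361.
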